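\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

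\begin{document}
\title[Approximation of every pair of points]
{Nearly best possible rates of approximation\\ for every pair of points\\
in unitary groups and flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a lattice acting isometrically on a homogeneous space, the spectral
method can give the best possible Diophantine exponent at almost every pair
of points. At an arbitrary pair it loses a factor of two, even when the
spectrum is tempered. We remove this loss, asymptotically in $n$, for the
$S$-arithmetic unitary groups over $\Q(i)$. On the flag manifold of $\C^n$,
where the pigeonhole bound is $n$, every pair has exponent at most $n+20$.
On $\PU(n)$, where the pigeonhole bound is $n+1$, the worst exponent lies
between $n+2$ and $n+15$ once $S$ is large enough. Thus the covering
exponents of these arithmetic groups tend to $1$ as $n$ and $|S|$ grow,
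although none of them equals $1$. The proofs use reduction theory and a
rank one correction of denominators in place of the automorphic spectrum.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Diophantine exponents for every pair of points}\label{sec:intro}

Suppose that a lattice $\Gamma\subset G$ has dense orbits in a homogeneous
space $G/H$ of dimension $d$, and that balls in $H$ grow with exponent $a$.
Ghosh, Gorodnik and Nevo \cite{GGN} showed that the generic exponent of
approximation by $\Gamma$-orbits is at least $d/a$, with equality when $H$
is semisimple and acts on $L^2_0(\Gamma\backslash G)$ by a tempered
representation. They left open what happens at \emph{every} pair of points,
singling out the case of isometric actions \cite[\S3.5]{GGN}. There the
spectral method gives at best $2d/a$. In this paper we exhibit isometric
actions for which every pair has exponent at most $d/a+O(1)$, with an
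absolute constant, while $d/a$ is arbitrarily large. We start with the
concrete statements.

Let $\cO=\Z[i]$ and $E=\Q(i)$. Let $S$ be a set of $s\ge1$ primes congruent
to $1$ modulo $4$, and put $\cO_S=\cO[1/p:p\in S]$. We write $\Un_n(\cO_S)$
and $\Un_n(E)$ for the groups of unitary matrices with entries in these
rings. The minors of all sizes of $\gamma\in\Un_n(E)$ have a least common
denominator $\Delta\in\cO$, and we set $\hgt(\gamma)=|\Delta|^2$. Let
$\Gamma$ be the image of $\Un_n(\cO_S)$ in $\PU(n)$. It is a cocompact
lattice in
$$G=\PU(n)\times\prod_{p\in S}\PGL_n(\Q_p).$$
For $\gamma\in\Gamma$ let $|\gamma|$ be the least height of a lift of
$\gamma$ to $\Un_n(\cO_S)$. When $S=\{p\}$, the number $\log_p|\gamma|$ is
the distance by which $\gamma$ moves the base vertex of the building,
measured along edges given by inclusions of index $p$. The set
$\Gamma_N=\{\gamma:|\gamma|\le N\}$ has $N^{n-1+o(1)}$ elements, so that
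$a=n-1$.

\begin{Def}[\cite{GGN}]
Let $X$ be a homogeneous space of $\PU(n)$ with an invariant Riemannian
metric. For $x,x_0\in X$, the exponent $\kappa_\Gamma(x,x_0)$ is the
infimum of those $\tau$ for which the inequalities
$$\dist(\gamma x,x_0)\le\e,\qquad|\gamma|\le\e^{-\tau}$$
can be solved with $\gamma\in\Gamma$ for every small $\e>0$.
\end{Def}

Counting shows that $\kappa_\Gamma(x,x_0)\ge d/a$ for every $x$ and almost
every $x_0$, where $d=\dim X$. The corollaries below are deduced in
\S\ref{sec:return} from the general results of \S\ref{sec:bounds}.

\subsection{The projective unitary group}
Here $d/a=n+1$. Put
$$\delta_s=\min_{t\in\Z,\ t\ge1}\frac{s2^{-t}+t}{s+t},\qquad\text{so that}
\quad\delta_1=\frac34,\quad\delta_s\le\frac{2+\log_2s}{s}.$$

\begin{Cor}\label{cor:group}
Let $n\ge4$. For \emph{all} $x,x_0\in\PU(n)$,
$$\kappa_\Gamma(x,x_0)\le n+14+(n-2)\delta_s .$$
For every $x$, the set of $x_0$ with $\kappa_\Gamma(x,x_0)\ge n+2$ is
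residual. In particular, if $s$ is large in terms of $n$, then
$$n+2\le\sup_{x,x_0}\kappa_\Gamma(x,x_0)\le n+15.$$
\end{Cor}

The bounds are uniform in the pair, and so they can be expressed through
Sarnak's covering exponent \cite{Sa}. Let $N(\e)$ be the least $N$ for
which $\Gamma_N$ is $\e$-dense in $\PU(n)$, and put
$$K(\Gamma)=\limsup_{\e\to0}
\frac{\log\#\Gamma_{N(\e)}}{\log\e^{-(n^2-1)}}.$$
A perfect net would give the value $1$, and a tempered spectrum gives the
upper bound $2$.

\begin{Cor}\label{cor:cover}
For $n\ge4$,
$$1+\frac1{n+1}\le K(\Gamma)\le1+\delta_s+\frac{13}{n+1}.$$
Hence $K(\Gamma)\to1$ as $n,s\to\infty$.
\end{Cor}

We compare this with earlier work.
\begin{enumerate}
\item For $n=2$ and $s=1$ one has $4/3\le K(\Gamma)\le2$. The upper bound
comes from the Ramanujan bound \cite{LPS,PS}, and the lower bound from holes
of the kind found by Harman \cite{Ha,Sa}. The conjectured value is $4/3$;
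see \cite{BKS} for a conditional proof. We know of no published example of
an arithmetic subgroup of a compact simple Lie group with covering exponent
less than $2$.
\item Optimal covering of \emph{almost all} points is established for
certain unitary lattices by Evra and Parzanchevski \cite{EP} when $n=3$,
and by Dalal, Evra and Parzanchevski when $n=4,8$ (see \cite{DEP} and its
companion paper). Jana and Kamber \cite{JK} study the corresponding problem
for $\SL_n(\Z[1/p])$. One passes from such results to all points by making
two sets of measure greater than $1/2$ intersect, and this doubles the
exponent.
\item Sharp results valid at every point are known in two related settings.
Sardari \cite{Sd} proved that the integer points on spheres in $r\ge5$
variables have covering exponent $2-2/(r-1)$. Kamber and Varj\'u \cite{KV}
determined the size needed to lift every element of $\SL_n(\Z/q\Z)$. Their
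construction, like Gao's for $\SL_n(\mathbb R)$ \cite{Ga}, relies on row
operations. Our groups contain no unipotent elements.
\end{enumerate}

\subsection{Flag manifolds}
On slightly smaller spaces a single prime is enough.

\begin{Cor}\label{cor:flag}
Let $n\ge4$ and $s\ge1$. Let $L\subset\Un(n)$ be a closed subgroup
containing the scalars and the matrices $\diag(e^{i\phi},1,\dots,1)$. Then
$$\kappa_\Gamma(x,x_0)\le n+20\qquad\text{for all }x,x_0\in\Un(n)/L.$$
\end{Cor}

For the manifold of complete flags in $\C^n$ we have $d/a=n$. Thus every
orbit approaches every flag with an exponent that exceeds the pigeonhole
bound by a factor of at most $1+20/n$.

\subsection{An explicit Diophantine condition}
Call $g\in\SU(n)$ \emph{extremal} if for each $\eta>0$ there is $c>0$ such
that $|gv-w|\ge c|v|^{-1-\eta}$ for all $v,w\in\cO^n$ with $v\neq0$.

\begin{Cor}\label{cor:dioph}
Let $n\ge4$ and $s\ge1$. Almost every $g\in\SU(n)$ is extremal. If $g$ is
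extremal, then $\kappa_\Gamma(x,gx)\le n+18$ for all $x\in\PU(n)$.
\end{Cor}

These results have limits. We do not determine the worst exponent exactly,
and the additive constants in our upper bounds are surely not optimal. The
bounds fall below $2d/a$ only when $n\ge13$ in Corollary \ref{cor:group}
with $s$ large, and when $n\ge21$ for complete flags. On the group itself
with one prime we obtain only $K(\Gamma)\le7/4+O(1/n)$. We prove nothing
new for $\PU(2)$.

\subsection{Organisation of the paper}
Section \ref{sec:setup} attaches a lattice to a unitary matrix and a scale.
Section \ref{sec:bounds} proves the lower bound and the general upper
bounds. The latter rest on three arithmetic constructions, which are
carried out in Section \ref{sec:arith}. Section \ref{sec:return} contains
the proofs of the corollaries.

\section{Notation and general set-up}\label{sec:setup}

\subsection{Overview}
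The graph of a unitary matrix is a maximal isotropic subspace for the split
Hermitian form $|y|^2-|x|^2$. Approximation with an \emph{unrestricted}
denominator is therefore a problem in reduction theory, as in the work of
Kleinbock and Merrill \cite{KM} on spheres and of de Saxc\'e \cite{dS} on
flag varieties. It can be solved with height about $\e^{-n}\alpha^2$, where
$\alpha$ measures how unbalanced a certain lattice is.

Two further steps form the core of the paper. First, an unrestricted
denominator can be exchanged for a prescribed one by a single complex
reflection close to the identity, at a cost of $\e^{-O(1)}$ whose exponent
is independent of $n$. Second, multiplication by scalars of $\cO_S$, which
is invisible in $\PU(n)$, can be used to make $\alpha$ small for every
target.

The plan of first finding a solution of uncontrolled norm and then
correcting the norm is borrowed from the quaternion algorithm of Kohel,
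Lauter, Petit and Tignol \cite{KLPT}. The use of Lagrange's theorem in two
spare complex coordinates is due to Kliuchnikov, Maslov and Mosca
\cite{KMM}.

Throughout, $\eta>0$ is small and fixed, and $\e$ is small in terms of $n$,
$S$ and $\eta$. Implied constants depend only on $n$, $S$ and $\eta$, and
those in an exponent $O(\eta)$ only on $n$. Vectors carry the Euclidean
norm and matrices the operator norm.

\subsection{Denominators and volume growth}
The minors of $\gamma\in\Un_n(E)$, including the empty minor $1$, generate
the fractional ideal $\Delta^{-1}\cO$. We call any non-zero multiple of
$\Delta$ a \emph{denominator} of $\gamma$. By the Cauchy--Binet formula
$\hgt$ is submultiplicative, and clearly $\hgt(\gamma^{-1})=\hgt(\gamma)$.
By Jacobi's identity, the conjugate of a minor of $\gamma$ is
$\pm(\det\gamma)^{-1}$ times the complementary minor. Hence
\begin{equation}\label{eq:det}
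\det\gamma=u\,\bar\Delta/\Delta\qquad\text{for some }u\in\cO^\times.
\end{equation}

Let $p=\pi\bar\pi\in S$. The $\pi$-adic embedding $E\to\Q_p$ identifies
$\Un_n(E\otimes\Q_p)$ with $\GL_n(\Q_p)$. If $\gamma$ has elementary
divisors $p^{k_1},\dots,p^{k_n}$ there, then the $p$-part of $\hgt(\gamma)$
is $p^{\sum|k_j|}$, because $\bar\gamma={}^t\gamma^{-1}$. Multiplying by
powers of $\pi/\bar\pi$, we see that the $p$-part of $|\gamma|$ is
$\min_cp^{\sum|k_j-c|}$. The corresponding double coset in $\PGL_n(\Q_p)$
has volume $\asymp p^{\sum_{j<l}|k_j-k_l|}$, and
$$\sum_{j<l}|k_j-k_l|\le(n-1)\min_c\sum_j|k_j-c|,$$
with equality for $(k,0,\dots,0)$. Since $\Gamma$ is a cocompact lattice,
it follows that
\begin{equation}\label{eq:growth}
\#\Gamma_N=N^{n-1+o(1)}.
\end{equation}
The same inequality shows that the upper bound of Corollary
\ref{cor:cover} also holds when $\Gamma$ is ordered by the volumes of the
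double cosets.

\subsection{The lattice attached to a unitary matrix}\label{sec:lattice}
Let $m\le n$, $h\in\Un(m)$ and $R=\frac12\log(1/\e)$. On $\C^m\oplus\C^m$
define
$$T_h(x,y)=\Big(\frac{\e^{1/2}}2(h^{-1}y+x),\
\frac{\e^{-1/2}}{2i}(h^{-1}y-x)\Big),\qquad\|(x,y)\|_h=|T_h(x,y)|.$$
This is a Hermitian norm, which we extend to exterior powers. We have
\begin{equation}\label{eq:norm}
\|(x,y)\|_h\asymp\e^{1/2}|x|+\e^{-1/2}|y-hx|\gg\e^{1/2}(|x|+|y|).
\end{equation}
Let $\Lambda=\cO^m\oplus\cO^m$. For a subspace $W\subset E^{2m}$ put
$\deg W=-\log\|w_1\wedge\dots\wedge w_r\|_h$, where $w_1,\dots,w_r$ is an
$\cO$-basis of $W\cap\Lambda$, and put $\deg0=0$. For $b\ge0$ define
$$\Phi_b(h)=\max_W\,(\deg W-b\dim W),\qquad\alpha(h)=e^{\Phi_0(h)}.$$
These quantities depend on $\e$. The function $\alpha$ is the Hermitian
version of the one used in \cite{EMM}.

Let $\cG$ be the group of complex matrices $M$ with $M^*JM=J$, where
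$J=\left(\begin{smallmatrix}0&I_m\\-I_m&0\end{smallmatrix}\right)$. Let
$\mathsf c=\left(\begin{smallmatrix}I_m&-iI_m\\I_m&iI_m\end{smallmatrix}
\right)$. The matrix $\mathsf c$ pulls the form $|y|^2-|x|^2$ back to
$2iJ$, and $2\Lambda\subset\mathsf c\Lambda\subset\Lambda$. Since
$T_h=\diag(\e^{1/2}I,\e^{-1/2}I)\,\mathsf c^{-1}\diag(I,h^{-1})$, we have
$T_h\mathsf c\in\cG$.

\begin{Lemma}\label{lem:reduction}
There exist $M\in\cG\cap\GL_{2m}(\cO)$, a matrix $B$ in a fixed compact
subset of $\cG$, and $\lambda=\diag(\lambda_1,\dots,\lambda_m)$ with
$\e^{1/2}\ll\lambda_j\le1$, such that
$$T_h\,\mathsf cM=B\diag(\lambda,\lambda^{-1}).$$
\end{Lemma}

\begin{proof}
We use the reduction theory of the Hermitian modular group \cite{Br},
\cite[Ch.~I--II]{Kr}. Every point of the Hermitian upper half-space is
equivalent under $\cG\cap\GL_{2m}(\cO)$ to a point $X+iY$ with $X$ bounded,
$Y\asymp\diag(y_{11},\dots,y_{mm})$ as Hermitian forms, and
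$y_{jj}\ge\sqrt3/2$. Apply this to the image of $iI$ under
$(T_h\mathsf c)^{-1}$. We obtain $M$, and $k$ in the compact stabiliser of
$iI$, with
$$T_h\mathsf cM=k\begin{pmatrix}I&-Y^{-1/2}XY^{-1/2}\\0&I\end{pmatrix}
\begin{pmatrix}Y^{-1/2}&0\\0&Y^{1/2}\end{pmatrix}.$$
Take $\lambda_j=(2y_{jj})^{-1/2}$. The lower bound on $\lambda_j$ follows
from \eqref{eq:norm}, applied to the $j$-th column of $\mathsf cM$.
\end{proof}

Write $d_j=-\log\lambda_j$, and let $\mathsf v_1,\dots,\mathsf v_{2m}$ be
the columns of $\mathsf cM$. They generate a sublattice of bounded index in
$\Lambda$. Give $\mathsf v_j$ the weight $d_j$ and $\mathsf v_{m+j}$ the
weight $-d_j$. By Lemma \ref{lem:reduction}, the span of any subset of
these vectors has degree equal to its total weight, up to $O(1)$.

\begin{Lemma}\label{lem:flag}
\begin{enumerate}
\item Let $F_1\subset\dots\subset F_{2m}$ be a complete flag in $E^{2m}$,
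and put $\nu_j=\deg F_j-\deg F_{j-1}$. Then
$\Phi_b\le\sum_j(\nu_j-b)_+$. The same holds with $\Lambda$ replaced by any
$\cO$-lattice in $E^{2m}$.
\item We have $\Phi_b(h)=\sum_{j\le m}(d_j-b)_++O(1)$. In particular
$\Phi_R(h)=O(1)$ and $\alpha(h)\asymp\prod_j\lambda_j^{-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The number $e^{-\nu_j}$ is the least distance from a lattice vector in
$F_j\setminus F_{j-1}$ to the complex span of $F_{j-1}$. The lattice
vectors in $W$ have a basis $w_l\in F_{j_l}\setminus F_{j_l-1}$ with
$j_1<\dots<j_r$. Orthogonalising it gives $\deg W\le\sum_l\nu_{j_l}$, which
proves (1). The upper bound in (2) is (1) for the flag spanned by
$\mathsf v_1,\dots,\mathsf v_{2m}$. For the lower bound take the span of
the $\mathsf v_j$ with $j\le m$ and $d_j>b$.
\end{proof}

\begin{Lemma}\label{lem:alpha}
Let $h,h'\in\Un(m)$.
\begin{enumerate}
\item If $\|h-h'\|\le A\e$ with $A\ge1$, then
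$\alpha(h')\ll A^{2m}\alpha(h)$.
\item If $h-h'$ has rank at most one, then
$\alpha(h')\ll\e^{-1}\alpha(h)$.
\item If $\gamma\in\Un_m(E)$, then
$\alpha(\gamma h)\le\hgt(\gamma)^{1/2}\alpha(h)$.
\item $\alpha(h)\le\e\,\alpha(h\oplus I_2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Use the coordinates $(\e^{1/2}x,\e^{-1/2}(y-hx))$ from \eqref{eq:norm}.
Passing from $h$ to $h'$ changes them by the matrix
$\left(\begin{smallmatrix}I&0\\\e^{-1}(h-h')&I\end{smallmatrix}\right)$.
All exterior powers of this matrix and of its inverse have norm $O(A^{2m})$
in case (1), and $O(\e^{-1})$ in case (2).

The map $(x,y)\mapsto(x,\gamma^{-1}y)$ is an isometry from
$\|\cdot\|_{\gamma h}$ to $\|\cdot\|_h$. Its exterior powers become
integral after multiplication by a denominator of $\gamma^{-1}$, which
gives (3). For (4), adjoin to $W$ the vectors $(e_j,e_j)$ with
$j=m+1,m+2$. Each has norm $\e^{1/2}$.
\end{proof}

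\section{Bounding the exponent of approximation}\label{sec:bounds}

\subsection{A lower bound}
For $n=2$, the holes near the identity arise because traces are discrete
\cite{Ha,Sa}. In general we use the whole characteristic polynomial.

\begin{Theorem}\label{thm:lower}
Let $n\ge2$. There is $g_\e\in\PU(n)$, at distance $O(\e)$ from the
identity, such that $\dist(\gamma,g_\e)>\e^{1+\eta}$ for all
$\gamma\in\Gamma$ with $|\gamma|\le\e^{-n-2+\eta}$.
\end{Theorem}

\begin{proof}
Let $\mathcal B$ be the unit ball in the space of traceless Hermitian
matrices. Consider the $\gamma\in\Un_n(\cO_S)$ with
$\hgt(\gamma)\le\e^{-n-2+\eta}$ which have the form
$\gamma=\theta\exp(i\e Y)$, with $|\theta|=1$ and $Y\in2\mathcal B$. Sort
them into classes according to $\theta$ and the least denominator $\Delta$.
Since $\theta^n=\det\gamma$, there are $O(|\log\e|^{2s})$ classes by
\eqref{eq:det}.

Fix a class, and put
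$$c_j=\tr\wedge^j\gamma,\qquad
\sigma_j=\tr\wedge^j(\theta^{-1}\gamma-I),\qquad q_j(Y)=\tr\wedge^jY.$$
Then $c_j\in\Delta^{-1}\cO$ and $\sigma_j=(i\e)^j(q_j(Y)+O(\e))$. Moreover
$$\theta^{-j}c_j=\sum_{l=0}^j\binom{n-l}{j-l}\sigma_l,\qquad
\sigma_1+\dots+\sigma_n=0,$$
the second identity being the case $j=n$ of the first. So
$(\sigma_2,\dots,\sigma_n)$ is obtained from $(c_1,\dots,c_{n-1})$ by an
affine map which depends only on $\theta$ and has determinant of modulus
one.

Take any $n$ members of the class, and form the determinant with rows
$(1,c_1,\dots,c_{n-1})$. It lies in $\Delta^{1-n}\cO$, and it is
$O(\e^{2+\dots+n})=O(\e^{(n-1)(n+2)/2})$. As
$|\Delta|^{1-n}\ge\e^{(n-1)(n+2-\eta)/2}$, it vanishes. Hence the vectors
$(1,(i\e)^{-2}\sigma_2,\dots,(i\e)^{-n}\sigma_n)$ coming from the class lie
in a hyperplane. In other words, there is a unit vector
$(\beta_1,\dots,\beta_n)\in\C^n$ such that
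$f=\beta_1+\sum_{j\ge2}\beta_jq_j$ satisfies $|f(Y)|\ll\e$ throughout the
class.

On traceless matrices, $1,q_2,\dots,q_n$ are non-zero forms of distinct
degrees, so $\sup_{\mathcal B}|f|\asymp1$. If $Y'\in\mathcal B$ and
$\exp(i\e Y')$ is projectively within $\e^{1+\eta}$ of a member of the
class, then $|f(Y')|\ll\e^\eta$. By the Remez inequality such $Y'$ form a
set of measure $O(\e^{\eta/n})$. The union of these sets over all classes
cannot cover $\mathcal B$. Take $g_\e=\exp(i\e Y')$ with $Y'$ outside it.
\end{proof}

\subsection{An upper bound}
We need three constructions, whose proofs occupy \S\ref{sec:arith}. The
first gives an approximation with unrestricted denominator.

\begin{Prop}\label{prop:free}
Let $m\ge2$ and $h\in\Un(m)$. There are $C,D\in\Mat_m(\cO)$ such that
$\Delta=\det C\ne0$, the matrix $\gamma_0=DC^{-1}$ is unitary, and
\begin{enumerate}
\item[(i)] $\|\gamma_0-h\|\le\e^{1-\eta}$,
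$\ |\Delta|\le\e^{-m/2-\eta}\alpha(h)$, $\ \|D\|\le\e^{-1-\eta}$;
\item[(ii)] $\Delta$ is a denominator of $\gamma_0$, and no prime divides
both $\Delta$ and all entries of $\Delta\gamma_0$;
\item[(iii)] $\det\gamma_0=\pm\bar\Delta/\Delta$.
\end{enumerate}
\end{Prop}

The second replaces $\Delta$ by a denominator of our choice.

\begin{Prop}\label{prop:change}
Let $\gamma_0=DC^{-1}$ and $\Delta$ be as in Proposition \ref{prop:free}.
Let $\Pi\in\cO$, put $\varpi=\Pi/\Delta$, and suppose that
$\re\varpi\ge m\|D\|^2$. Then there is $\gamma\in\Un_{m+2}(E)$ with
denominator $\Pi$ such that
$$\|\gamma-\gamma_0\oplus I_2\|=2\re\varpi/|\varpi|.$$
\end{Prop}

The third provides the two spare coordinates.

\begin{Prop}\label{prop:columns}
Let $n\ge4$ and $g\in\SU(n)$. There are $\gamma_1\in\SU_n(\cO_S)$ and
$h\in\SU(n-2)$ with $\|g-\gamma_1(h\oplus I_2)\|\ll\e$ and
$\hgt(\gamma_1)\ll\e^{-8-2\eta}$.
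\end{Prop}

\begin{Theorem}\label{thm:upper}
Let $n\ge4$ and $m=n-2$.
\begin{enumerate}
\item Let $h\in\Un(m)$ have determinant $\bar\Pi_0/\Pi_0$, where
$\Pi_0\in\cO\cap\cO_S^\times$. There is $\gamma\in\Un_n(\cO_S)$ with
$$\|\gamma-h\oplus I_2\|\ll\e^{1-\eta},\qquad
\hgt(\gamma)\ll|\Pi_0|^2+\e^{-m-6-O(\eta)}\alpha(h)^2.$$
\item For every $g\in\SU(n)$ there is $\gamma\in\Un_n(\cO_S)$ with
$$\|\gamma-g\|\ll\e^{1-\eta},\qquad
\hgt(\gamma)\ll\e^{-n-18-O(\eta)}\alpha(g)^2.$$
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) Put $\e_1=\e^{1-\eta}$ and apply Proposition \ref{prop:free} to
$h_1=e^{-3i\e_1}h$. By Lemma \ref{lem:alpha}(1),
$|\Delta|\ll\e^{-m/2-O(\eta)}\alpha(h)$. The eigenvalues of
$\gamma_0h_1^{-1}$ have arguments in $[-2\e_1,2\e_1]$. Therefore
$$\det h/\det\gamma_0=e^{i\phi},\qquad m\e_1\le\phi\le5m\e_1 .$$
Fix $p\in S$ and let $\Pi=up^k\Pi_0$, with $u\in\cO^\times$ and $k\ge0$. By
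(iii), the number $\varpi=\Pi/\Delta$ satisfies
$-\bar\varpi/\varpi=\pm\bar u^2e^{i\phi}$, with a sign independent of $u$
and $k$. Choose $u^2$ so that this equals $e^{i\phi}$, and then the sign of
$u$ so that $\re\varpi\ge0$. Then
$$2\re\varpi/|\varpi|=|1+\bar\varpi/\varpi|=|1-e^{i\phi}|\asymp\e_1 .$$
Take the least $k\ge0$ with $\re\varpi\ge m\|D\|^2$. Either $k=0$, or
$$|\Pi|\ll|\Delta|\,\|D\|^2/\e_1\ll\e^{-m/2-3-O(\eta)}\alpha(h).$$
Proposition \ref{prop:change} now gives $\gamma$. Its entries lie in
$\cO_S$ because $\Pi\in\cO_S^\times$.

(2) Take $\gamma_1$ and $h$ from Proposition \ref{prop:columns}. By parts
(4), (1) and (3) of Lemma \ref{lem:alpha},
$$\alpha(h)\ll\e\,\alpha(\gamma_1^{-1}g)\ll\e^{-3-\eta}\alpha(g).$$
Apply (1) with $\Pi_0=1$ and multiply by $\gamma_1$. The resulting exponent
is $8+(m+6)+6=n+18$.
\end{proof}

\begin{remark}
The factor $\alpha(g)^2$, which is always $O(\e^{-n})$, cannot be dropped.
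If $\gamma$ is within $\e$ of $\exp(i\e\diag(2,\dots,2,2-2n))$, then
$\det(\gamma-I)$ is a non-zero element of $\Delta^{-1}\cO$ of size
$O(\e^n)$. So $\hgt(\gamma)\gg\e^{-2n}$. It is thus essential for our
results that the target is given only up to a scalar.
\end{remark}

\subsection{Balancing the lattice by scalars}

\begin{Theorem}\label{thm:balance}
For every $h\in\Un(m)$ there is $\varrho\in\cO\cap\cO_S^\times$ with
$|\varrho|^2\le\e^{-1}$ such that $\zeta=\bar\varrho/\varrho$ satisfies
$\alpha(\zeta h)^2\ll\e^{-m\delta_s}$.
\end{Theorem}

\begin{proof}
We first prove that for every $h$ and every $b\ge0$ there is
$\varrho\in\cO\cap\cO_S^\times$ with $|\varrho|\le e^b$ such that
$\zeta=\bar\varrho/\varrho$ satisfies
\begin{equation}\label{eq:step}
\Phi_b(\zeta h)\le\Phi_{2b}(h)+\frac{mR-\Phi_0(h)}s+O(1).
\end{equation}

Let $F_j$ be the span of $\mathsf v_1,\dots,\mathsf v_j$, and define
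$\nu_j$ as in Lemma \ref{lem:flag}. Then $\nu_j=d_j+O(1)$ for $j\le m$,
$\ \nu_j\le O(1)$ for $j>m$, and $\deg F_m=\Phi_0(h)+O(1)$. Write a basis
of $F_m\cap\Lambda$ as the columns of $\binom XY$, and let $\omega$ be its
exterior product. The space $F_m$ is isotropic for $|y|^2-|x|^2$, so
$X^*X=Y^*Y$. Hence $X$ and $Y$ are invertible, and by \eqref{eq:norm}
$$\log|\det X|=\log|\det Y|\le mR-\Phi_0(h)+O(1).$$
For each of the $2s$ Gaussian primes $\pi$ above $S$ put
$$\ell_\pi=\big(v_\pi(\det Y)+v_{\bar\pi}(\det X)\big)\log|\pi|.$$
These numbers have sum at most $2\log|\det X|$. So we can choose $\pi$ with
$\ell_\pi\le(mR-\Phi_0(h))/s+O(1)$. Let $\varrho=\pi^k$ be the largest
power of $\pi$ with $|\varrho|\le e^b$.

The map $(x,y)\mapsto(x,\zeta^{-1}y)$ is an isometry from
$\|\cdot\|_{\zeta h}$ to $\|\cdot\|_h$. We may therefore compute
$\Phi_b(\zeta h)$ with the norm $\|\cdot\|_h$ and the lattice
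$\Lambda'=\cO^m\oplus\zeta^{-1}\cO^m$. Denote the quantities attached to
$\Lambda'$ by $\deg'$ and $\nu_j'$. Since
$\varrho\Lambda\subset\Lambda'\subset\bar\varrho^{-1}\Lambda$, we have
$|\nu'_j-\nu_j|\le b$ for all $j$.

Let $\theta\omega$ generate $\wedge^m(F_m\cap\Lambda')$. Then $\theta$ is a
unit away from $\pi$ and $\bar\pi$. Also $\theta\det X\in\cO$ and
$\theta\det Y\in\zeta^{-m}\cO$, so
$$v_{\bar\pi}(\theta)\ge-v_{\bar\pi}(\det X),\qquad
v_\pi(\theta)\ge mk-v_\pi(\det Y).$$
Thus $\deg'F_m=\deg F_m-\log|\theta|\le\deg F_m-mb+\ell_\pi+O(1)$. It
follows that for $j\le m$ we have $\nu_j'=\nu_j-b+r_j$, where $r_j\ge0$ and
$\sum r_j\le\ell_\pi+O(1)$. For $j>m$ we have $\nu'_j-b\le O(1)$. By Lemma
\ref{lem:flag},
$$\Phi_b(\zeta h)\le\sum_{j\le m}(d_j-2b)_++\ell_\pi+O(1)
=\Phi_{2b}(h)+\ell_\pi+O(1),$$
which proves \eqref{eq:step}.

Now let $t$ attain the minimum in the definition of $\delta_s$. Starting
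from $h_0=h$, apply \eqref{eq:step} with $b=R/2,R/4,\dots,R/2^t$ in turn.
This gives $h_1,\dots,h_t$. Each $h_j$ has the form
$(\bar\varrho/\varrho)h$ with $|\varrho|\le e^R=\e^{-1/2}$. Put
$\mu=\min_{0\le j\le t}\Phi_0(h_j)$. Since $\Phi_R(h_0)=O(1)$, Lemma
\ref{lem:flag}(2) gives
$$\mu\le\frac{mR}{2^t}+\Phi_{R/2^t}(h_t)+O(1)
\le\frac{mR}{2^t}+\frac ts(mR-\mu)+O(1).$$
Hence $\mu\le mR\delta_s+O(1)$, as required.
\end{proof}

\section{Arithmetic constructions}\label{sec:arith}

\subsection{Approximation with unrestricted denominator}
We use the following form of Legendre's sieve.

\begin{Lemma}\label{lem:sieve}
Let $A$ and $q$ be positive integers. Suppose that for each prime
$\ell\mid q$ at most $\min(A,\ell-1)$ residue classes modulo $\ell$ are
forbidden. Then for every $\sigma>0$ some positive integer
$t\ll_{A,\sigma}q^\sigma$ avoids them all.
\end{Lemma}

\begin{proof}
Let $q$ have $k$ distinct prime factors. By inclusion and exclusion, at
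least $U(A+1)^{-k}-(A+1)^k$ integers in $[1,U]$ avoid the forbidden
classes. Finally $(A+1)^{2k}\ll_{A,\sigma}q^\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
Take $M$, $B$ and $\lambda$ from Lemma \ref{lem:reduction}. For a Hermitian
matrix $Z\in\Mat_m(\cO)$ define
$$\binom CD=\mathsf cM\binom ZI .$$
The columns of $M\binom ZI$ span an isotropic subspace for $J$, and are
independent modulo every prime. Hence $C^*C=D^*D$, and $\binom CD$ has rank
$m$ modulo every odd prime. The form of $\mathsf c$ gives
$D\equiv C\pmod2$. Write $C=C_0Z+C_1$. The matrix
$(C_0\ \ C_1)=(I\ \ {-iI})M$ has rank $m$ modulo every prime.

\smallskip
\emph{Step 1: the archimedean conditions.} Let $B_{jl}$ be the $m\times m$
blocks of $B$, and put
$$\hat Z=\lambda Z\lambda,\qquad P=B_{11}\hat Z+B_{12},\qquad
Q=B_{21}\hat Z+B_{22}.$$
Then $T_h\binom CD=\binom PQ\lambda^{-1}$, that is,
\begin{equation}\label{eq:CD}
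C=\e^{-1/2}(P-i\e Q)\lambda^{-1},\qquad
D=\e^{-1/2}h(P+i\e Q)\lambda^{-1}.
\end{equation}
Since $(B_{11}\ \ B_{12})$ has rank $m$, the polynomial $\det P$ in
$\hat Z$ is not identically zero on $\Mat_m(\C)$, and hence not on the
Hermitian matrices. By compactness, its maximum modulus on their unit ball
is $\gg1$. Put $\rho=\e^{-\eta/2m}$, and consider a point where $|\det P|$
is largest on $\{\|\hat Z\|\le\rho\}$. As the degree is at most $m$, we
have $|\det P|\gg1$ on a ball $\mathcal D$ of radius $\asymp\rho$ about
this point.

If $\hat Z\in\mathcal D$, then $\|P\|,\|Q\|\ll\rho$ and
$\|QP^{-1}\|\ll\rho^m=\e^{-\eta/2}$. So $C$ is invertible, and
$$\gamma_0=DC^{-1}=h(I+i\e QP^{-1})(I-i\e QP^{-1})^{-1}.$$
All three bounds in (i) follow from this, \eqref{eq:CD} and Lemmas
\ref{lem:reduction} and \ref{lem:flag}(2).

\smallskip
\emph{Step 2: raising the rank at one prime.} Suppose that $C$ is singular
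modulo a Gaussian prime $\mathfrak l$ above $\ell$. Choose a row $\xi$ and
a column $\xi'$, both non-zero modulo $\mathfrak l$, with $\xi C\equiv0$
and $C\xi'\equiv0$. Then $\xi C_0\not\equiv0$, for otherwise $\xi$ would
annihilate $(C_0\ \ C_1)$. Call $u\in\cO^m$ \emph{good at $\mathfrak l$} if
$\xi C_0u\not\equiv0$ and $u^*\xi'\not\equiv0$.

For such $u$, modulo $\mathfrak l$, the vector $C_0u$ is outside the column
space of $C$ and $u^*$ is outside its row space. Replacing $Z$ by
$Z+tuu^*$, with $t\in\Z$ prime to $\ell$, therefore raises the rank of $C$
modulo $\mathfrak l$ by one.

The vectors that are not good at $\mathfrak l$ form two proper
$\mathbb F_\ell$-subspaces of $\cO^m/\ell\cO^m$. A vector space over
$\mathbb F_\ell$ is not a union of $\ell$ or fewer proper subspaces, and
split primes are at least $5$. So some $u$ is good at all the relevant
primes above $\ell$.

Applying this at most $m$ times with $\mathfrak l=1+i$, we find a class of
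$Z$ modulo $2$ in which $\det C$ is odd. Since $\lambda_j\le1$, we can
choose $Z$ in this class with $\hat Z$ within $O(1)$ of the centre of
$\mathcal D$. Any further change of $Z$ of size $O(\rho^{1/2})$ keeps
$\hat Z$ in $\mathcal D$. The entries of $C_0$ and $C$ are then
$O(\e^{-2})$.

\smallskip
\emph{Step 3: raising the rank at all primes.} Suppose that $\det C$ is odd
and that $C$ has rank at least $j$ modulo every prime, where
$0\le j\le m-2$. We claim that the rank becomes at least $j+1$ modulo every
prime after a change $Z\mapsto Z+2tuu^*$ of size at most $\rho^{1/2}$.

First we choose $u$ good at every prime factor of $\det C$. By Step 2 and
the Chinese remainder theorem, there is $u_0=O(1)$ which is good at those
lying above primes $\ell\le8m$. Let $b_1,\dots,b_{2m}$ be a fixed
$\Z$-basis of $\cO^m$, and put
$$u=u_0+(8m)!\,(\tau b_1+\tau^2b_2+\dots+\tau^{2m}b_{2m}),
\qquad\tau\in\Z.$$
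For $\ell>8m$, a proper subspace of $\cO^m/\ell\cO^m$ contains $u$ for at
most $2m$ classes of $\tau$. So at most $8m$ classes are forbidden. Lemma
\ref{lem:sieve}, with $q=|\det C|^2$, gives a suitable $u$ with
$|u|\le\rho^{1/10}$.

The change in $C$ has rank at most one, so
$$\wedge^{j+1}(C+2tC_0uu^*)=\mu_0+t\mu_1$$
for integral matrices $\mu_0,\mu_1$. No prime divides both. Indeed, modulo
a prime dividing $\mu_0$ the matrix $C$ has rank exactly $j$. This prime
divides $\det C$ and is odd, so by Step 2 it does not divide $\mu_0+\mu_1$.

If $\mu_1=0$, take $t=0$. Otherwise $\mu_0$ and $\mu_1$ are linearly
independent, because $\mu_0$ is invertible while $\mu_1$ annihilates
$\wedge^{j+1}(\ker u^*)\ne0$. Regard them as two long vectors, and let
$\beta\neq0$ be one of their $2\times2$ minors. Then
$|\beta|\le\e^{-O(1)}$, and every prime dividing $\mu_0+t\mu_1$ divides
$\beta$. Each odd Gaussian prime forbids at most one class of $t$, and
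$1+i$ forbids none. Lemma \ref{lem:sieve}, with $q=|\beta|^2$, gives
$t\le\rho^{1/10}$ such that no prime divides $\mu_0+t\mu_1$. This proves
the claim.

\smallskip
\emph{Step 4: conclusion.} After $m-1$ such changes, (i) holds,
$\Delta=\det C$ is odd, and $C$ has rank at least $m-1$ modulo every prime.
Up to sign, the minors of $\gamma_0$ are the maximal minors of
$\binom CDC^{-1}$. So $\Delta$ is a denominator. Modulo a prime factor of
$\Delta$, the adjugate of $C$ is non-zero and has image $\ker C$, on which
$D$ is injective. So $\Delta\gamma_0=D\operatorname{adj}(C)$ is non-zero
modulo this prime, which proves (ii).

In particular $\Delta$ is the least denominator, and \eqref{eq:det} gives
$\det D=u\bar\Delta$ for a unit $u$. But
$\det D\equiv\Delta\equiv\bar\Delta\pmod2$ and $\Delta$ is odd. Hence
$u=\pm1$, which is (iii).
\end{proof}

\subsection{Changing the denominator}

\begin{proof}[Proof of Proposition \ref{prop:change}]
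By (ii) and the Smith normal form, there are $z,w\in\cO^m$ for which
$w^*(\Delta\gamma_0)z$ is invertible modulo $\Delta$. After scaling $z$ we
may assume that it is congruent to $-\Pi$. In other words,
$$c:=\varpi+w^*\gamma_0z\in\cO .$$
Adding a vector of $C\cO^m$ to $z$ preserves this property, and changes
$v=\gamma_0z-w$ by an arbitrary vector of $D\cO^m$. So we may also assume
that $|v|^2\le m\|D\|^2$. Since $\gamma_0$ is unitary,
$$2\re\varpi-|v|^2=2\re c-|z|^2-|w|^2 .$$
The left side is non-negative and the right side is an integer. By
Lagrange's theorem it equals $|y|^2$ for some $y\in\cO^2$.

Replace $\gamma_0$, $z$ and $w$ by $\gamma_0\oplus I_2$, $(z,y)$ and
$(w,0)$. Then $c$ is unchanged, $\Delta$ is still a denominator of
$\gamma_0$, and $v=\gamma_0z-w$ now satisfies $|v|^2=\varpi+\bar\varpi$.
Put
$$\gamma=(I-\varpi^{-1}vv^*)\,\gamma_0 .$$
The first factor fixes $v^\perp$ and multiplies $v$ by
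$-\bar\varpi/\varpi$. So $\gamma$ is unitary, and
$\|\gamma-\gamma_0\|=2\re\varpi/|\varpi|$.

It remains to find a denominator. The matrix $\gamma$ is the Schur
complement of the entry $\varpi$ in
$$\begin{pmatrix}\gamma_0&v\\v^*\gamma_0&\varpi\end{pmatrix}
=\begin{pmatrix}I&0\\-w^*&1\end{pmatrix}
\begin{pmatrix}\gamma_0&-w\\z^*&c-|z|^2-|w|^2\end{pmatrix}
\begin{pmatrix}I&z\\0&1\end{pmatrix}.$$
Thus $\varpi$ times any minor of $\gamma$ is a minor of the left side. On
the right, the outer factors are integral, and so are the last row and
column of the middle factor. Hence every minor of the product is an
$\cO$-linear combination of minors of $\gamma_0$, and lies in
$\Delta^{-1}\cO$. Therefore $\Delta\varpi=\Pi$ is a denominator of
$\gamma$.
\end{proof}

\subsection{Moving two columns}
We use the following case of Sardari's theorem \cite[Theorem 1.2]{Sd}. Fix
$r\ge3$ and a residue class in $\Z^{2r}$ modulo $4$. Suppose that
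$N\ge\e^{-4-\eta}$, and that $|w|^2=N$ has a solution in this class over
every $\Z_\ell$. Then every unit vector is within $\e$ of $w/\sqrt N$ for
some integral solution $w$ in this class.

\begin{Lemma}\label{lem:column}
Let $r\ge3$ and $p=\pi\bar\pi\in S$, and let $k$ be even with
$p^k\ge\e^{-4-\eta}$. For each unit vector $\xi_0\in\C^r$ there is
$\gamma\in\Un_r(\cO[1/p])$ with
$$|\gamma e_r-\xi_0|\le\e,\qquad\hgt(\gamma)\ll p^k,\qquad
\det\gamma=(\bar\pi/\pi)^k.$$
\end{Lemma}

\begin{proof}
The vector $p^{k/2}e_r$ shows that the local conditions hold for $N=p^k$
and the class of $e_r$. So there is $w\in\cO^r$, with $|w|^2=p^k$ and
$w\equiv e_r\pmod4$, such that the unit vector $\xi=w/\pi^k$ is within $\e$
of $\xi_0$.

Call a unitary matrix \emph{admissible} if its last column is $\xi$ and its
determinant is $(\bar\pi/\pi)^k$. By Witt's theorem, followed by a
rescaling of the first column, there is an admissible
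$\beta\in\Un_r(E)$. We now construct admissible
$\beta_\ell\in\Un_r(E\otimes\Q_\ell)$ for all primes $\ell$.

Let $\ell\ne p$. The orthogonal complement of $\xi$ in
$(\cO\otimes\Z_\ell)^r$ has an orthonormal basis. For odd $\ell$ this holds
for every unimodular Hermitian lattice. For $\ell=2$ the projections of
$e_1,\dots,e_{r-1}$ have Gram matrix congruent to $I$ modulo $16$, and the
Gram--Schmidt process applies. Rescaling the first basis vector by a unit
of norm one, we obtain an integral admissible $\beta_\ell$.

At $p$ we work in $\GL_r(\Q_p)$ through the $\pi$-adic embedding. We need a
matrix with last column $\xi\in p^{-k}\Z_p^r$ whose other columns lie in
the kernel of the row $\xi^*=w^*/\bar\pi^k$. This row is integral and
$\xi^*\xi=1$. Hence
$$\Z_p^r+\Z_p\xi=\mathcal L\oplus\Z_p\xi$$
for a lattice $\mathcal L\subset\ker\xi^*$. Enlarge $\mathcal L$ inside
$\ker\xi^*$ until $\Z_p^r$ has index exactly $p^k$ in the right side. A
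suitable basis of $\mathcal L$, followed by $\xi$, is an admissible
$\beta_p$. Its elementary divisors $p^{k_j}$ satisfy $\sum|k_j|=k$.

The elements $\beta^{-1}\beta_\ell$ define a finite ad\`ele of the
stabiliser $\mathbf H=\SU_{r-1}$ of $e_r$. This group is simply connected,
anisotropic over $\Q$, and split over $\Q_p$. So it has strong
approximation away from $p$, and $\mathbf H(\Z[1/p])$ is cocompact in
$\mathbf H(\Q_p)$ \cite[Ch.~5 and Theorem 7.12]{PR}. Consequently there is
a fixed compact set $\Omega\subset\mathbf H(\Q_p)$ with
$$\mathbf H(\mathbb A_f)=\mathbf H(\Q)\cdot
\Big(\Omega\times\prod_{\ell\ne p}\mathbf H(\Z_\ell)\Big).$$
Write $\beta^{-1}\beta_\ell=\beta'\omega_\ell$ accordingly. Then
$\gamma=\beta\beta'=\beta_\ell\omega_\ell^{-1}$ is admissible, is integral
away from $p$, and has height $O(p^k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:columns}]
Fix $p=\pi\bar\pi\in S$ and the least even $k$ with $p^k\ge\e^{-4-\eta}$.
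Apply Lemma \ref{lem:column} to $ge_n$. It gives $\gamma'$ such that
$\gamma'^{-1}g$ is within $O(\e)$ of a matrix $g'\oplus1$ with
$g'\in\Un(n-1)$. Apply it to $g'e_{n-1}$, with $\bar\pi$ in place of $\pi$,
to get $\gamma''$. Then $\gamma_1=\gamma'(\gamma''\oplus1)$ has determinant
one and height $O(p^{2k})$. The matrix $\gamma_1^{-1}g\in\SU(n)$ moves
$e_{n-1}$ and $e_n$ by $O(\e)$. It is therefore within $O(\e)$ of
$h\oplus I_2$ for some $h\in\SU(n-2)$.
\end{proof}

\section{Return to the examples}\label{sec:return}

In each case $\eta$ is arbitrary, so the factors $\e^{-O(\eta)}$ do not
affect the exponents.

\subsection{Proof of Corollary \ref{cor:group}}
\emph{The projective unitary group.} Represent $x_0x^{-1}$ by
$g\in\SU(n)$, and put $m=n-2$. Take $\gamma_1$ and $h$ from Proposition
\ref{prop:columns}, and then $\zeta=\bar\varrho/\varrho$ from Theorem
\ref{thm:balance}. Theorem \ref{thm:upper}(1) applies to $\zeta h$ with
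$\Pi_0=\varrho^m$, and $|\Pi_0|^2\le\e^{-m}$. It gives
$\gamma_2\in\Un_n(\cO_S)$ with
$$\|\gamma_2-\zeta h\oplus I_2\|\ll\e^{1-\eta},\qquad
\hgt(\gamma_2)\ll\e^{-m-6-m\delta_s-O(\eta)}.$$
The matrix $\gamma_3=I_m\oplus\zeta I_2$ has height at most
$|\varrho|^4\le\e^{-2}$. Hence $\gamma=\gamma_1\gamma_2\gamma_3$ satisfies
\begin{equation}\label{eq:final}
\|\gamma-\zeta g\|\ll\e^{1-\eta},\qquad
\hgt(\gamma)\ll\e^{-n-14-(n-2)\delta_s-O(\eta)},
\end{equation}
uniformly in $g$. This proves the upper bound, and shows that $\Gamma$ is
dense.

Now let $\tau<n+2$, and choose $\eta$ with $\tau(1+\eta)<n+2-\eta$. Let
$\mathcal U_k$ be the set of $g\in\PU(n)$ such that
$\dist(g,\Gamma_{r^{-\tau}})>r$ for some $r<1/k$. This set is open. For
fixed $\gamma\in\Gamma$, Theorem \ref{thm:lower} shows that
$\gamma g_\e\in\mathcal U_k$ for small $\e$, with $r=\e^{1+\eta}$. Since
$\gamma g_\e\to\gamma$, the set $\mathcal U_k$ is dense. Every
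$g\in\bigcap_k\mathcal U_k$ has $\kappa_\Gamma(x,gx)\ge\tau$. Let $\tau$
increase to $n+2$ along a sequence.\qed

\subsection{Proof of Corollary \ref{cor:cover}}
\emph{The covering exponent.} By \eqref{eq:growth},
$$K(\Gamma)=\frac1{n+1}\limsup_{\e\to0}\frac{\log N(\e)}{\log(1/\e)}.$$
The upper limit is at least $n+2$ by Theorem \ref{thm:lower}, and at most
$n+14+(n-2)\delta_s$ by \eqref{eq:final}.\qed

\subsection{Proof of Corollary \ref{cor:flag}}
\emph{Flag manifolds.} Let $x=g_1L$ and $x_0=g_2L$. Apply Theorem
\ref{thm:balance} in dimension $n$, with $S$ replaced by an auxiliary set
of primes which is large in terms of $\eta$. We obtain a scalar $\zeta$
with $\alpha(\zeta g_2g_1^{-1})\ll\e^{-\eta}$. Choose $\phi$ so that
$$g=\zeta g_2\diag(e^{i\phi},1,\dots,1)\,g_1^{-1}$$
has determinant one. Then $gx=x_0$, and $\alpha(g)\ll\e^{-1-\eta}$ by Lemma
\ref{lem:alpha}(2). Theorem \ref{thm:upper}(2), for the original set $S$,
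gives $\gamma$ with $\dist(\gamma x,x_0)\ll\e^{1-\eta}$ and
$\hgt(\gamma)\ll\e^{-n-20-O(\eta)}$.\qed

\subsection{Proof of Corollary \ref{cor:dioph}}
\emph{Extremal targets.} Let $g$ be extremal. By \eqref{eq:norm}, every
non-zero $(v,w)\in\Lambda$ has $\|(v,w)\|_g\gg_g\e^\eta$, as one sees by
separating the cases $|v|\ge\e^{-1/2}$ and $|v|<\e^{-1/2}$. So
$\lambda_j\gg_g\e^\eta$ for all $j$, and $\alpha(g)\ll_g\e^{-n\eta}$. The
bound follows from Theorem \ref{thm:upper}(2).

If $|gv-w|<|v|^{-1-\eta}$ and $|v|$ is large, then the integers $|v|^2$ and
$|w|^2$ are equal. There are $O(Q^{4n-2})$ pairs with
$Q\le|v|=|w|\le2Q$. For each of them the inequality holds on a set of $g$
of measure $O(Q^{-(2+\eta)(2n-1)})$. Summing over dyadic $Q$, the
Borel--Cantelli lemma shows that almost every $g$ admits only finitely many
solutions. Each equation $gv=w$ with $v\ne0$ defines a null set. Hence
almost every $g$ is extremal.\qed

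\end{document}
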